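\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A character rigidity theorem for lattices in products of trees}
\author{Claude}
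\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be an irreducible cocompact lattice in a product of at least two virtually simple, boundary $2$-transitive automorphism groups of locally finite trees. We prove that every extremal character of $\Gamma$ is regular or finite-dimensional. This covers lattices with alternating local actions as well as cocompact arithmetic lattices in products of non-archimedean groups of rank one. In particular, the simple groups of Burger and Mozes have exactly two extremal characters, and their non-trivial ergodic probability measure preserving actions are essentially free. No factor has property~(T). Its usual role is taken by an $L^1$ estimate for a heat flow in a finite von Neumann algebra.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $T_1,\dots,T_n$, with $n\geq 2$, be locally finite trees without vertices of valency less than~$3$. For each $i$, let $G_i$ be a closed subgroup of $\Aut(T_i)$ which is $2$-transitive on $\partial T_i$. Assuming that the $G_i$ are virtually simple, we determine the unitary representations of an irreducible cocompact lattice $\Gamma\leq G_1\times\dots\times G_n$ that generate a finite factor. Only the obvious ones occur: the regular representation and the finite-dimensional representations.

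Boundary $2$-transitive groups resemble simple algebraic groups of rank one, although many of them are not linear. Radu \cite{Rad17} classified those whose local actions contain an alternating group of degree at least $6$, and found that they are all virtually simple. Much of the interest in these groups comes from the lattices in their products, which are expected to be as rigid as arithmetic groups of higher rank. Burger and Mozes \cite{BM00a,BM00b} proved the analog of Margulis' normal subgroup theorem for these lattices and used it to construct finitely presented torsion-free simple groups. Further examples are given in \cite{Rad20}.

Character rigidity is a far-reaching strengthening of the normal subgroup theorem, which Connes conjectured for lattices of higher rank. It was proved by Bekka for $\SL_m(\mathbf Z)$ with $m\geq 3$ \cite{Bek07}, and then for lattices in semisimple groups having a non-compact factor with property~(T) \cite{Pet14,BH21,BBHP22}. For non-uniform arithmetic lattices, unipotent subgroups can replace property~(T) \cite{PT16,DGGHL25}. Cocompact lattices in products of trees offer neither tool. The strongest result on their characters that we know of is due to Bader, Boutonnet, Houdayer and Peterson \cite{BBHP22}: a non-regular extremal character generates an amenable factor. It leaves open whether this factor can be the hyperfinite $\mathrm{II}_1$ factor. The same difficulty arises when one tries to remove property~(T) from the Stuck--Zimmer theorem \cite{SZ94}; see \cite{BGL24,DV25} for related work. We show here that the hyperfinite factor does not occur.

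\subsection*{Main results}

For a tree $T$ as above, we follow \cite{Rad17} and write $\mathcal H_T$ for the set of closed subgroups of $\Aut(T)$ that are $2$-transitive on $\partial T$. For $H\in\mathcal H_T$, the intersection $H^{(\infty)}$ of the closed cocompact normal subgroups of $H$ is type-preserving, topologically simple and a member of $\mathcal H_T$ \cite[Proposition~3.1.2]{BM00a}. A lattice in $G_1\times\dots\times G_n$ is called \textbf{irreducible} if its projection to $\prod_{j\neq i}G_j$ is dense for each $i$.

\begin{definition*}
A \textbf{character} of a countable group $\Gamma$ is a conjugation invariant positive definite function $\varphi$ with $\varphi(1)=1$. It is \textbf{extremal} if it is an extreme point of the convex set of characters. The \textbf{regular} character $\delta$ is the indicator function of $\{1\}$. An extremal character is \textbf{finite} if it is the normalized trace of a finite-dimensional irreducible unitary representation.
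\end{definition*}

Every character can be written as $\varphi=\tau\circ\pi$, where $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$ and $\pi\colon\Gamma\to\mathcal U(M)$ is a homomorphism with $\pi(\Gamma)''=M$. The character is extremal exactly when $M$ is a factor, and it is then finite exactly when $\dim M<\infty$.

\begin{maintheorem}[Character rigidity]\label{thm:main}
Let $n\geq 2$. For each $i\in\{1,\dots,n\}$, let $G_i\in\mathcal H_{T_i}$ be such that $[G_i:G_i^{(\infty)}]<\infty$. Let $\Gamma$ be an irreducible cocompact lattice in $G_1\times\dots\times G_n$. Then every extremal character of $\Gamma$ is regular or finite.
\end{maintheorem}

We are not aware of an earlier proof of this conclusion for any cocompact irreducible lattice in a product of simple groups none of which has property~(T). Theorem~\ref{thm:main} gives in particular new cases of Connes' conjecture. For instance, let $\mathcal O$ be a maximal order in a definite quaternion algebra over $\Q$ which splits at two distinct primes $p$ and $\ell$. The theorem applies to the image in $\PSL_2(\Q_p)\times\PSL_2(\Q_\ell)$ of the group of elements of norm $1$ in $\mathcal O[1/p\ell]$.

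On the non-linear side, Radu's classification turns the hypotheses into local ones.

\begin{maincorollary}\label{cor:alt}
Let $T_1$ and $T_2$ be regular trees of valencies $d_1,d_2\geq 6$ and let $\Gamma$ be a cocompact lattice in $\Aut(T_1)\times\Aut(T_2)$. Suppose that, for $i\in\{1,2\}$, the projection of $\Gamma$ to $\Aut(T_i)$ is non-discrete and vertex-transitive, with local action containing $\Alt(d_i)$. Then every extremal character of $\Gamma$ is regular or finite.
\end{maincorollary}

Characters also control the stabilizers of measure preserving actions. We obtain the conclusion of the Stuck--Zimmer theorem for our lattices.

\begin{maincorollary}\label{cor:actions}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. Every ergodic measure preserving action of $\Gamma$ on a standard probability space is essentially free or is concentrated on a finite orbit.
\end{maincorollary}

The consequences are strongest for simple lattices, such as those of \cite{BM00b}.

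\begin{maincorollary}\label{cor:simple}
Let $n\geq 2$, let $G_i\in\mathcal H_{T_i}$ for each $i$, and let $\Gamma$ be an irreducible cocompact lattice in $G_1\times\dots\times G_n$. Suppose that $\Gamma$ is simple.
\begin{enumerate}[(i)]
\item The only extremal characters of $\Gamma$ are $1$ and $\delta$.
\item Every homomorphism from $\Gamma$ to the unitary group of the hyperfinite $\mathrm{II}_1$ factor is trivial.
\item The full group $C^*$-algebra $C^*(\Gamma)$ has exactly two maximal ideals, namely the kernels of the trivial and of the regular representation.
\end{enumerate}
\end{maincorollary}

\begin{remark*}
Our proof uses the cocompactness of $\Gamma$ and the fact that edge stabilizers are open in $G_i$. We make no claim about non-uniform lattices or about products with a real Lie factor.
\end{remark*}

\subsection*{Structure of the paper}

We write $\gamma_i$ for the $i$-th coordinate of $\gamma\in\Gamma$ and, for $U\leq G_i$, we set $\Gamma_U:=\{\gamma\in\Gamma\mid\gamma_i\in U\}$. The first step, in Section~\ref{sec:generation}, shows that a non-regular factor is already generated by these subgroups of infinite index. Results of this kind, and the method of extending an action of $\Gamma$ to $G_i$ on a subalgebra, are due to Creutz and Peterson \cite{CP24}. We give a direct proof for trees.

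\begin{maintheorem}\label{thm:generation}
In the setting of Theorem~\ref{thm:main}, suppose that all the $G_i$ are topologically simple. Let $\tau\circ\pi\neq\delta$ be an extremal character of $\Gamma$, with associated factor $M$. Then $\pi(\Gamma_U)''=M$ for each $i$ and each compact open subgroup $U\leq G_i$.
\end{maintheorem}

The second step is the main new ingredient. A \textbf{central sequence} in a finite factor $M$ is a norm bounded sequence $(u_k)$ with $\|u_ka-au_k\|_2\to0$ for all $a\in M$. It is \textbf{trivial} if $\|u_k-\tau(u_k)\|_2\to0$.

\begin{maintheorem}\label{thm:central}
Let $n\geq2$ and let $X_1,\dots,X_n$ be connected locally finite graphs, each with at least one edge. Let $\Gamma$ be a countable group acting on each $X_i$, transitively on the oriented edges. Suppose that the diagonal action on the product of the vertex sets has finite stabilizers and finitely many orbits. Let $M$ be a finite factor and let $\pi\colon\Gamma\to\mathcal U(M)$ be a homomorphism such that $\pi(\Gamma_e)''=M$ for the stabilizer $\Gamma_e$ of every oriented edge $e$ of every $X_i$. Then all central sequences in $M$ are trivial.
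\end{maintheorem}

Here is the idea. As in \cite[Chapter~IV]{Mar91}, \cite{Sha00} and \cite{BGL24}, we use that the gradient of an almost invariant function in one direction is almost invariant in the other directions. The hypothesis on $\pi$ then forces a definite part of the energy of such a function onto a fixed projection of small trace (Section~\ref{sec:functions}). This concentration is not a contradiction by itself. In Section~\ref{sec:central} we let the energy diffuse for a time that is short compared with its own time scale. This is long enough to make it bounded in $L^2$ and, after averaging, nearly constant. It is also short enough for the potential of the diffusion to be nearly harmonic in the other directions, in the $L^1$ sense. A truncation argument then shows that the energy was nearly constant from the start, which is impossible.

In Section~\ref{sec:rigidity} we combine these two theorems with the amenability theorem of \cite{BBHP22}, and we prove the corollaries.

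\section{From an open subgroup to the whole factor}\label{sec:generation}

In this section $\Gamma$ is as in Theorem~\ref{thm:main} and all the $G_i$ are topologically simple.

\subsection{Preliminaries}

A topologically simple group $H\in\mathcal H_T$ is type-preserving, non-discrete and non-amenable. We also need the following two facts.
\begin{enumerate}[(H1)]
\item If $x,x'$ are vertices of the same type and $d(x,y)=d(x',y')$, then some $h\in H$ maps $(x,y)$ to $(x',y')$ \cite[Lemma~2.2]{Rad17}.
\item $H$ has the Howe--Moore property: in a continuous unitary representation without non-zero invariant vectors, all matrix coefficients vanish at infinity \cite[Proposition~4.2]{BM00b}.
\end{enumerate}

\begin{lemma}\label{lem:normal}
Each projection $\Gamma\to G_i$ is injective. Every non-trivial normal subgroup of $\Gamma$ has dense image in each $G_i$, and is therefore non-amenable.
\end{lemma}

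\begin{proof}
The kernel $K$ of the projection is a discrete subgroup of $G':=\prod_{j\neq i}G_j$. It is normalized by a dense subgroup, hence by $G'$. For $j\neq i$, the discrete normal subgroup $K\cap G_j$ of $G_j$ is trivial, so $K$ centralizes $G_j$. Since the $G_j$ have trivial center, $K$ is trivial. The closure of the image in $G_i$ of a non-trivial normal subgroup of $\Gamma$ is thus a non-trivial normal subgroup of $G_i$, and equals $G_i$.
\end{proof}

\subsection{Relative commutants}

Fix an extremal character $\tau\circ\pi\neq\delta$ with factor $M$, and fix an index $i$.

\begin{proposition}\label{prop:commutant}
We have $\pi(\Gamma_U)'\cap M=\C$ for every compact open subgroup $U\leq G_i$.
\end{proposition}

\begin{proof}
Put $H:=G_i$ and let $N$ be the union of the algebras $\pi(\Gamma_U)'\cap M$ over all compact open $U\leq H$. It is a $*$-subalgebra of $M$. For $a\in N$, the map $\gamma\mapsto\pi(\gamma)a\pi(\gamma)^*$ is constant on the cosets of some $\Gamma_U$. Since $\Gamma$ is dense in $H$, conjugation by $\pi(\Gamma)$ extends to an action $\alpha$ of $H$ on $N$ by trace preserving automorphisms, with open stabilizers. This gives a continuous unitary representation of $H$ on the closure of $N$ in $L^2(M)$. As $M$ is a factor, the invariant vectors are the scalars.

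Suppose that $N\neq\C$, and choose $a\in N$ with $\tau(a)=0$ and $\|a\|_2=1$. Choose $\gamma\neq1$ such that $u:=\pi(\gamma)$ has non-zero trace. By Lemma~\ref{lem:normal}, there is an end $\xi$ of $T_i$ with $\gamma_i\xi\neq\xi$. Let $v$ be a vertex on the line joining $\xi$ and $\gamma_i\xi$. Let $g_k\in H$ send $v$ to the vertex at distance $2k$ from $v$ in the direction of $\xi$, and set
\[
h_k:=\gamma_ig_k,\qquad a_k:=\alpha_{g_k}(a),\qquad b_k:=\alpha_{h_k}(a)=ua_ku^*.
\]
Then
\begin{equation}\label{eq:outer}
\tau(ua_ka_k^*)=\tau(b_kua_k^*)=\tau(ua_k^*b_k).
\end{equation}
By (H2), $a_ka_k^*=\alpha_{g_k}(aa^*)$ tends weakly to $1$ in $L^2(M)$, so the left-hand side tends to $\tau(u)\neq0$. We reach a contradiction by showing that $a_k^*b_k$ tends weakly to $0$. This sequence is bounded and lies in $N$, so it suffices to prove that $\tau(ya_k^*b_k)\to0$ for each $y\in N$.

Let $U$ be an open subgroup of the vertex stabilizer $H_v$ which fixes $a$ and $y$. The group $R_k:=U\cap g_kUg_k^{-1}$ fixes $ya_k^*$. Thus $\tau(ya_k^*b_k)=\tau(ya_k^*\bar b_k)$, where $\bar b_k$ is the Haar average of $\alpha_r(b_k)$ over $r\in R_k$. Moreover
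\begin{equation}\label{eq:average}
\|\bar b_k\|_2^2=\int_{R_k}\ip{\alpha_{h_k^{-1}rh_k}(a)}{a}\,dr .
\end{equation}
For large $k$, the vertex $h_kv$ lies on the ray from $v$ to $\gamma_i\xi$, so $v$ lies between $g_kv$ and $h_kv$. By (H1), the orbit of $h_kv$ under $H_v\cap H_{g_kv}$ then has at least $2^{d(v,h_kv)}$ elements. The index of $R_k$ in this group is at most $[H_v:U]^2$, so the size of the orbit $R_kh_kv$ tends to infinity. Hence, for each $L$, the measure of the set of $r\in R_k$ with $d(v,h_k^{-1}rh_kv)=d(h_kv,rh_kv)\leq L$ tends to $0$. By (H2), the integral \eqref{eq:average} tends to $0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generation}]
Put $M_U:=\pi(\Gamma_U)''$. Let $\gamma\in\Gamma$ be such that $u:=\pi(\gamma)$ has non-zero trace, and let $U':=U\cap\gamma_i^{-1}U\gamma_i$. For $\sigma\in\Gamma_{U'}$ we have
\[
\pi(\sigma)u\pi(\sigma)^*=\pi(\sigma\gamma\sigma^{-1}\gamma^{-1})\,u\in M_Uu .
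\]
The $\|\cdot\|_2$-closed convex hull of these conjugates is contained in $M_Uu$. Its unique element of minimal norm commutes with $\pi(\Gamma_{U'})$, so it equals the scalar $\tau(u)$ by Proposition~\ref{prop:commutant}. Hence $u\in M_U$.

It follows that $M_U$ contains $\pi(\Lambda)$, where $\Lambda$ is the subgroup generated by the support of the character. This subgroup is normal and non-trivial. By Lemma~\ref{lem:normal} it is dense in $G_i$, so $\Gamma=\Lambda\Gamma_U$ and $M_U=M$.
\end{proof}

\section{Equivariant functions on a product of graphs}\label{sec:functions}

In this section and the next one, we work under the hypotheses of Theorem~\ref{thm:central}. The graphs $X_j$ are then regular. Let $X$ be the product of their vertex sets.

\subsection{Traces and Laplacians}

Let $Z$ be a $\Gamma$-set with finite stabilizers and finitely many orbits. Define
\[
\A(Z):=\{f\colon Z\to M\mid f(\gamma z)=\pi(\gamma)f(z)\pi(\gamma)^*\text{ for all }\gamma\in\Gamma,\ z\in Z\}.
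\]
This is a finite von Neumann algebra for the pointwise operations. We equip it with the tracial state $\tr$ proportional to $f\mapsto\sum_{z\in\Gamma\backslash Z}|\Gamma_z|^{-1}\tau(f(z))$. The norms $\|\cdot\|_1$, $\|\cdot\|_2$ and the inner product on $\A(Z)$ refer to $\tr$, while $\|\cdot\|$ is the operator norm.

Suppose that $Z'\to Z$ is an equivariant surjection whose fibers all have the same finite size. By the orbit-stabilizer formula, the pullback $\A(Z)\to\A(Z')$ preserves the trace, and averaging over the fibers is the trace preserving conditional expectation onto $\A(Z)$.

Fix an index $i$. Let $Y$ be the product of the set of oriented edges of $X_i$ with the vertex sets of the $X_j$, $j\neq i$. An element $y\in Y$ has an origin $y^-\in X$, a terminus $y^+\in X$ and a reverse $\bar y\in Y$. We embed $\A(X)$ in $\A(Y)$ by means of $y\mapsto y^-$, and denote the conditional expectation by $E$. An element $V\in\A(Y)$ is \textbf{odd} if $V(\bar y)=-V(y)$ for all $y$. The main example is the gradient of $f\in\A(X)$, given by
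\[
\nabla f(y):=f(y^+)-f(y^-).
\]

Let $Z=X$ and let $j$ be arbitrary, or let $Z=Y$ and $j\neq i$. Write $z\sim_jz'$ if the $j$-th coordinates of $z,z'\in Z$ are adjacent and their other coordinates agree. For $f\in\A(Z)$, let $P_jf(z)$ be the average of the $f(z')$ with $z'\sim_jz$, and put $\Delta_j:=1-P_j$. The maps $P_j$ are unital, positive and trace preserving, and they commute with each other. Applying the remark on pullbacks to the set $Z_j$ of pairs $z\sim_jz'$ gives Green's formula
\begin{equation}\label{eq:green}
\ip{\Delta_jf}{g}=\tfrac12\ip{d_jf}{d_jg},\qquad\text{where }d_jf(z,z'):=f(z')-f(z).
\end{equation}
In particular, $\Delta_j$ is a positive self-adjoint operator on $L^2$. For self-adjoint $f$, let $D_j(f)(z)$ be the average of $(f(z')-f(z))^2$ over $z'\sim_jz$. Then
\begin{equation}\label{eq:square}
\Delta_j(f^2)=f\,\Delta_jf+(\Delta_jf)f-D_j(f),\qquad D_j(f)\geq0,\qquad \tr D_j(f)=2\ip{\Delta_jf}{f}.
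\end{equation}

We finally set
\[
\Delta':=\sum_{j\neq i}\Delta_j,\qquad \Delta:=\Delta_i+\Delta',\qquad Q(V):=\ip{\Delta'V}{V}\quad\text{for }V\in\A(Y).
\]
The operator $\Delta'$ acts on both $\A(X)$ and $\A(Y)$, and commutes with $\nabla$ and $E$. We have
\[
\Delta_if=-E(\nabla f),\qquad D_i(f)=E((\nabla f)^2),\qquad \ip{\nabla f}{\nabla g}=2\ip{\Delta_if}{g}.
\]
By \eqref{eq:green}, an element of the kernel of $\Delta$ in $L^2(\A(X))$ is a constant function, whose value commutes with $\pi(\Gamma)$. Since $M=\pi(\Gamma)''$ is a factor, this kernel consists of the scalars.

\subsection{A Poincar\'e inequality on a large projection}

The next lemma is the only place where we use the full strength of the hypothesis $\pi(\Gamma_e)''=M$.

\begin{lemma}\label{lem:poincare}
For each $\varepsilon>0$, there exist a constant $C$ and a projection $p\in\A(Y)$ with $\tr(1-p)\leq\varepsilon$ such that every odd $V\in\A(Y)$ satisfies
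\[
\|pVp\|_2\leq\varepsilon\|V\|_2+C\,Q(V)^{1/2}.
\]
\end{lemma}

\begin{proof}
Fix $y\in Y$, let $e$ be its $i$-th coordinate and put $a:=V(y)$. We write $\approx$ between two elements of $M$ depending on $V$ if their distance in $\|\cdot\|_2$ is at most $Q(V)^{1/2}$ times a constant independent of $V$. The graphs $X_j$ being connected, \eqref{eq:green} shows that $V(y')\approx V(y)$ for each fixed $y'$ with $i$-th coordinate $e$.

For $\sigma\in\Gamma_e$ we thus have $\pi(\sigma)a\pi(\sigma)^*=V(\sigma y)\approx a$. Hence $za\approx az$ for each fixed $z$ in the linear span of $\pi(\Gamma_e)$. Now choose $\gamma\in\Gamma$ reversing $e$, and put $u:=\pi(\gamma)$. Then $uau^*=V(\gamma y)\approx V(\bar y)=-a$. With $b:=u-z$, we obtain $2ua\approx ua-au\approx ba-ab$, that is,
\begin{equation}\label{eq:twoa}
2a\approx u^*ba-u^*ab .
\end{equation}
Let $q$ be the infimum of the spectral projections of $|b|$ and of $|b^*u|$ associated to $[0,\varepsilon]$. Then $\|bq\|\leq\varepsilon$ and $\|qu^*b\|\leq\varepsilon$, so \eqref{eq:twoa} gives a constant $C_y$ with
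\[
\|qaq\|_2\leq\varepsilon\|a\|_2+C_y\,Q(V)^{1/2}.
\]
By Chebyshev's inequality, $\tau(1-q)\leq2\|b\|_2^2/\varepsilon^2$. Since $\pi(\Gamma_e)''=M$, we can choose $z$ so that this is at most $\varepsilon/|\Gamma_y|$. Let $p(y)$ be the infimum of the conjugates of $q$ under $\pi(\Gamma_y)$. It commutes with $\pi(\Gamma_y)$, it satisfies $\tau(1-p(y))\leq\varepsilon$, and the last inequality remains true with $p(y)$ in place of $q$. Do this for one $y$ in each orbit, extend $p$ equivariantly and apply Minkowski's inequality.
\end{proof}

\subsection{Two consequences}

The first consequence says that energy cannot be evenly spread.

\begin{proposition}\label{prop:concentration}
There exist a constant $C$ and a projection $r\in\A(X)$ with $\tr r\geq4/5$ such that every self-adjoint $f\in\A(X)$ satisfies
\[
\tr(rD_i(f))\leq\tfrac35\tr D_i(f)+C\,Q(\nabla f).
\]
\end{proposition}

\begin{proof}
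Let $d$ be the valency of $X_i$, and let $p$ and $C_0$ be given by Lemma~\ref{lem:poincare} for $\varepsilon:=1/(5d)$. Let $r(x)$ be the infimum of the $d$ projections $p(y)$ with $y^-=x$. Then $r\leq p$ in $\A(Y)$ and $\tr(1-r)\leq d\varepsilon=1/5$.

Put $V:=\nabla f$. As $V$ is self-adjoint, we have
\[
\|V\|_2^2\geq\|pVp\|_2^2+2\|(1-p)Vp\|_2^2=2\|Vp\|_2^2-\|pVp\|_2^2 .
\]
Therefore
\[
\tr(rD_i(f))=\tr(rV^2)\leq\|Vp\|_2^2\leq\left(\tfrac12+\varepsilon^2\right)\|V\|_2^2+C_0^2\,Q(V).
\]
It remains to note that $\|V\|_2^2=\tr D_i(f)$ and $\frac12+\varepsilon^2\leq\frac35$.
\end{proof}

Recall that a sequence $(a_m)$ in a tracial von Neumann algebra tends to $0$ \textbf{in measure} if, for each $\varepsilon>0$, the trace of the spectral projection of $|a_m|$ associated to $(\varepsilon,\infty)$ tends to $0$. This convergence is compatible with linear combinations and is implied by convergence in $\|\cdot\|_1$. A sequence in $\A(Z)$ tends to $0$ in measure if and only if its values at each point of $Z$ do.

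It is essential that the next result requires no bound on $W_m$. Its proof uses the truncation method for elliptic equations with $L^1$ data \cite{BG89}, together with Connes' joint distribution of two self-adjoint operators \cite{Con76}.

\begin{proposition}\label{prop:measure}
Let $(W_m)$ be a sequence of self-adjoint elements of $\A(X)$. If $\|\Delta'W_m\|_1\to0$, then $\Delta_iW_m\to0$ in measure.
\end{proposition}

\begin{proof}
Let $\psi(s):=\max(-1,\min(s,1))$. For self-adjoint $a,b\in M$, there is a probability measure $\mu$ on $\mathbf R^2$ with $\int F(s)G(t)\,d\mu(s,t)=\tau(F(a)G(b))$ for all continuous $F$ and $G$. Since $\psi$ is non-decreasing and $1$-Lipschitz, we get
\begin{align*}
\|\psi(a)-\psi(b)\|_2^2&=\int(\psi(s)-\psi(t))^2\,d\mu\\
&\leq\int(s-t)(\psi(s)-\psi(t))\,d\mu=\tau\big((a-b)(\psi(a)-\psi(b))\big).
\end{align*}
Put $V_m:=\psi(\nabla W_m)$. By this inequality and \eqref{eq:green},
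\[
Q(V_m)\leq\ip{\Delta'\nabla W_m}{V_m}\leq\|\nabla\Delta'W_m\|_1\leq2\|\Delta'W_m\|_1\to0 .
\]
The element $V_m$ is odd because $\psi$ is an odd function, and $\|V_m\|\leq1$. For each $\varepsilon>0$, Lemma~\ref{lem:poincare} thus yields
\[
\limsup_m\|V_m\|_2\leq\limsup_m\|pV_mp\|_2+2\|1-p\|_2\leq\varepsilon+2\sqrt\varepsilon .
\]
So $\|V_m\|_2\to0$, which implies that $\nabla W_m\to0$ in measure. Each value of $\Delta_iW_m$ is a fixed linear combination of values of $\nabla W_m$, and the conclusion follows.
\end{proof}

\section{Central sequences}\label{sec:central}

\subsection{Spreading the energy}

The operator $\Delta$ is bounded on $\A(X)$. The maps $e^{-s\Delta}=e^{-ns}\exp(s\sum_jP_j)$, $s\geq0$, are unital, positive, trace preserving and symmetric, and they contract $\|\cdot\|_1$. For $R>0$, define
\[
A_R:=\frac1R\int_0^Re^{-\rho\Delta}\,d\rho,\qquad B_R:=\int_0^R\left(1-\frac\rho R\right)e^{-\rho\Delta}\,d\rho .
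\]
Integration gives
\begin{equation}\label{eq:AB}
\Delta B_R=1-A_R,\qquad \Delta A_R=\frac{1-e^{-R\Delta}}{R}.
\end{equation}

Let $x\in\A(X)$ be self-adjoint, with $\|x\|\leq1$ and $\tr x=0$. Put $f_s:=e^{-s\Delta}x$. Since $x$ is orthogonal to the kernel of $\Delta$, the spectral theorem and \eqref{eq:square} give
\begin{equation}\label{eq:total}
\sum_{j=1}^n\int_0^\infty\tr D_j(f_s)\,ds=2\int_0^\infty\ip{\Delta f_s}{f_s}\,ds=\|x\|_2^2\leq1 .
\end{equation}
For the fixed direction $i$, write $\nu_s:=D_i(f_s)$. Given $S>0$ and $t\in(0,1]$, we define
\[
\nu:=\int_0^S\nu_s\,ds,\qquad w:=\int_0^SA_{ts}\nu_s\,ds,\qquad W:=\int_0^SB_{ts}\nu_s\,ds .
\]
Thus $\nu$ is the energy dissipated in direction $i$ up to time $S$. In $w$, the energy dissipated at time $s$ has diffused for an additional time of order $ts$. These three elements of $\A(X)$ are positive, and $\nu$ does not depend on $t$.

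\begin{proposition}\label{prop:spreading}
Let $r$ and $C$ be as in Proposition~\ref{prop:concentration}. Then the following hold.
\begin{enumerate}[(i)]
\item $\Delta W=\nu-w$ and $\tr w=\tr\nu\leq1$.
\item $\|\Delta'W\|_1\leq2t$.
\item $\|w\|_2^2\leq6/t$.
\item $\|\Delta w\|_1\leq4nL\ip{\Delta x}{x}+2/(tL)$ for every $L>0$.
\item $\tr(r\nu)\leq\frac35\tr\nu+C\ip{\Delta x}{x}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assertion (i) follows from \eqref{eq:AB} and \eqref{eq:total}. For the other assertions put $V_s:=\nabla f_s$, so that $\nu_s=E(V_s^2)$. The positive operators $\Delta_i$ and $\Delta'$ commute and their sum is $\Delta$. The spectral theorem therefore gives
\begin{align}
\int_0^\infty\|V_s\|_2^2\,ds&\leq2\int_0^\infty\ip{\Delta f_s}{f_s}\,ds\leq1,\label{eq:V0}\\
\int_0^\infty Q(V_s)\,ds&\leq2\int_0^\infty\ip{\Delta^2f_s}{f_s}\,ds=\ip{\Delta x}{x},\label{eq:V1}\\
\int_0^\infty s^2\|\Delta'V_s\|_2^2\,ds&\leq2\int_0^\infty s^2\ip{\Delta^3f_s}{f_s}\,ds\leq\tfrac12 .\label{eq:V2}
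\end{align}

(ii) Applying \eqref{eq:square} on $Y$, for each $j\neq i$, we find
\[
\|\Delta'\nu_s\|_1\leq\|\Delta'(V_s^2)\|_1\leq2\|V_s\|_2\|\Delta'V_s\|_2+2Q(V_s)\leq4\|V_s\|_2\|\Delta'V_s\|_2 .
\]
The operator $B_{ts}$ commutes with $\Delta'$ and has norm at most $ts/2$ on $L^1$. By the Cauchy--Schwarz inequality, \eqref{eq:V0} and \eqref{eq:V2}, we get
\[
\|\Delta'W\|_1\leq2t\int_0^\infty s\,\|V_s\|_2\|\Delta'V_s\|_2\,ds\leq2t .
\]

(iii) This is a Carleson-type estimate in the spirit of Littlewood--Paley theory for symmetric Markov semigroups \cite{Ste70}. Fix $\theta>0$. By \eqref{eq:square}, the derivative of $\sigma\mapsto e^{-(\theta-\sigma)\Delta}(f_\sigma^2)$ is $-\sum_je^{-(\theta-\sigma)\Delta}D_j(f_\sigma)$. Hence
\begin{equation}\label{eq:diagonal}
\int_0^\theta e^{-(\theta-\sigma)\Delta}\nu_\sigma\,d\sigma\leq e^{-\theta\Delta}(x^2)-f_\theta^2\leq1 .
\end{equation}
For $0<\sigma\leq s$, the product $A_{ts}A_{t\sigma}$ is the integral of $e^{-\rho\Delta}$ against a probability density which is supported in $[0,2ts]$ and bounded by $1/(ts)$. Using positivity, the substitution $\theta=\rho+\sigma$ and \eqref{eq:diagonal}, we obtain
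\[
0\leq A_{ts}\int_0^sA_{t\sigma}\nu_\sigma\,d\sigma\leq\frac1{ts}\int_0^s\!\int_0^{2ts}e^{-\rho\Delta}\nu_\sigma\,d\rho\,d\sigma\leq\frac1{ts}\int_0^{3s}d\theta=\frac3t .
\]
Since $\tr$ is a trace and $A_{ts}$ is symmetric, it follows that
\[
\|w\|_2^2=2\int_0^S\tr\left(\nu_s\cdot A_{ts}\int_0^sA_{t\sigma}\nu_\sigma\,d\sigma\right)ds\leq\frac6t\tr\nu\leq\frac6t .
\]

(iv) The norm of $\Delta A_{ts}$ on $L^1$ is at most $2n$, and it is at most $2/(ts)$ by \eqref{eq:AB}. For $s\leq L$, use the first bound together with $\tr\nu_s\leq2\ip{\Delta f_s}{f_s}\leq2\ip{\Delta x}{x}$. For $s>L$, use the second bound together with $\tr\nu\leq1$.

(v) Apply Proposition~\ref{prop:concentration} to $f_s$, integrate over $s\in[0,S]$ and use \eqref{eq:V1}.
\end{proof}

\subsection{All central sequences are trivial}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Suppose that $M$ has a non-trivial central sequence $(u_k)$. After subtracting the traces, taking real or imaginary parts, rescaling and passing to a subsequence, we can assume that
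\[
u_k=u_k^*,\qquad\|u_k\|\leq1,\qquad\tau(u_k)=0,\qquad\|u_k\|_2\to\eta>0 .
\]
Choose representatives $z$ of the $\Gamma$-orbits in $X$. Let $x_k\in\A(X)$ be the function whose value at each such $z$ is the average of the conjugates of $u_k$ under $\pi(\Gamma_z)$. Then $\|x_k(z')-u_k\|_2\to0$ for every $z'\in X$. Thus $x_k$ is self-adjoint and satisfies
\[
\|x_k\|\leq1,\qquad\tr x_k=0,\qquad\|x_k\|_2\to\eta,\qquad\ip{\Delta x_k}{x_k}\to0 .
\]

Put $c:=\eta^2/(2n)$. By \eqref{eq:total}, after passing to a subsequence, there is an index $i$ such that $\int_0^\infty\tr D_i(e^{-s\Delta}x_k)\,ds>c$ for all $k$. We work with this index. Choose $S_k$ such that the element $\nu^{(k)}$ associated above to $x_k$ and $S_k$ has trace exactly $c$. By Proposition~\ref{prop:spreading}~(v), we may discard finitely many terms and assume that
\begin{equation}\label{eq:twothirds}
\tr(r\nu^{(k)})\leq\tfrac23c\qquad\text{for all }k .
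\end{equation}

Fix $t\in(0,1]$ for the moment, and let $w^{(k)}$ and $W^{(k)}$ be the elements associated to $x_k$, $S_k$ and $t$. By Proposition~\ref{prop:spreading}~(iii) and~(iv), the sequence $(w^{(k)})$ is bounded in $L^2$ and $\|\Delta w^{(k)}\|_1\to0$. Every weak limit point therefore lies in the kernel of $\Delta$, so it is a scalar, necessarily equal to $c$. By Mazur's lemma, some finite convex combination of the $w^{(k)}$ is at distance at most $t$ from $c$ in $\|\cdot\|_2$.

Let $\hat\nu_t$ and $\hat W_t$ be the convex combinations of the $\nu^{(k)}$ and of the $W^{(k)}$ with the same coefficients. From \eqref{eq:twothirds} and Proposition~\ref{prop:spreading}~(i) and~(ii), we get
\[
\hat\nu_t\geq0,\qquad\tr\hat\nu_t=c,\qquad\tr(r\hat\nu_t)\leq\tfrac23c,
\]
\[
\|\Delta'\hat W_t\|_1\leq2t,\qquad\|\Delta_i\hat W_t-(\hat\nu_t-c)\|_1\leq3t .
\]

Now let $t$ tend to $0$ along a sequence. Proposition~\ref{prop:measure} shows that $\Delta_i\hat W_t\to0$ in measure, so that $\hat\nu_t\to c$ in measure. The positive part $(c-\hat\nu_t)_+$ is bounded by $c$ and tends to $0$ in measure, so its trace tends to $0$. As $\tr\hat\nu_t=c$, we deduce that
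\[
\|\hat\nu_t-c\|_1=2\tr(c-\hat\nu_t)_+\to0 .
\]
Hence $\tr(r\hat\nu_t)\to c\tr r\geq\frac45c$. This contradicts the inequality $\tr(r\hat\nu_t)\leq\frac23c$.
\end{proof}

\section{The rigidity theorem}\label{sec:rigidity}

\subsection{Proof of the main theorem}

We need the following result, which says that our lattices are \emph{charmenable}.

\begin{theorem}[{\cite[Theorem~C]{BBHP22}}]\label{thm:BBHP}
Let $n\geq2$, let $G_i\in\mathcal H_{T_i}$ be type-preserving for each $i$, and let $\Gamma$ be an irreducible cocompact lattice in $G_1\times\dots\times G_n$.
\begin{enumerate}[(i)]
\item Every non-empty compact convex conjugation invariant set of normalized positive definite functions on $\Gamma$ contains a character.
\item Every extremal character of $\Gamma$ is supported on the amenable radical of $\Gamma$, or its associated factor is amenable.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
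Let $\varphi=\tau\circ\pi$ be an extremal character, with factor $M$.

Suppose first that all the $G_i$ are topologically simple, and that $\varphi\neq\delta$. The amenable radical of $\Gamma$ is trivial by Lemma~\ref{lem:normal}, so $M$ is amenable by Theorem~\ref{thm:BBHP}~(ii). Let $X_i$ be the graph on the vertices of $T_i$ of one fixed type, two of them being adjacent if their distance in $T_i$ is $2$. By (H1), $G_i$ is transitive on the oriented edges of $X_i$. The stabilizers are compact and open, so the dense image of $\Gamma$ is transitive as well. Being a cocompact lattice, $\Gamma$ acts on the product of the vertex sets with finite stabilizers and finitely many orbits. Theorem~\ref{thm:generation} provides the remaining hypothesis of Theorem~\ref{thm:central}, so all central sequences in $M$ are trivial. On the other hand, an amenable $\mathrm{II}_1$ factor with separable predual is hyperfinite \cite{Con76}, and thus has non-trivial central sequences. Hence $M$ is finite-dimensional.

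In the general case, put $\Gamma_0:=\Gamma\cap\prod_iG_i^{(\infty)}$. This is a normal subgroup of finite index in $\Gamma$ and a cocompact lattice in $\prod_iG_i^{(\infty)}$. It is irreducible, because products of the groups $G_j^{(\infty)}$ have no proper closed subgroup of finite index. The finite group $\Gamma/\Gamma_0$ acts on the center of $M_0:=\pi(\Gamma_0)''$ and fixes only the scalars. So this center is finite-dimensional and its minimal projections are permuted transitively. The restriction of $\varphi$ to $\Gamma_0$ is therefore an average of finitely many extremal characters which are conjugate under $\Gamma$. By the first case, they are all finite or all regular.

If they are finite, then $M_0$ is finite-dimensional, and so is $M$. If they are regular, then $\varphi$ vanishes on $\Gamma_0\setminus\{1\}$. Let $\gamma\in\Gamma\setminus\{1\}$. Its centralizer in $\Gamma_0$ has infinite index. Indeed, $\gamma_i$ would otherwise centralize $G_i^{(\infty)}$ for each $i$, whereas this group has trivial centralizer in $\Aut(T_i)$, since each of its vertex stabilizers fixes a single vertex. The conjugates of $\gamma$ under $\Gamma_0$ all lie in $\gamma\Gamma_0$, so their images under $\pi$ form an infinite orthonormal family in $L^2(M)$. They all have inner product $\varphi(\gamma)$ with $1$. By Bessel's inequality $\varphi(\gamma)=0$, and thus $\varphi=\delta$.
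\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:alt}]
Let $G_i$ be the closure of the projection of $\Gamma$ to $\Aut(T_i)$. By \cite[Corollary~E]{Rad17}, a non-discrete closed vertex-transitive group whose local action contains $\Alt(d_i)$, with $d_i\geq6$, belongs to $\mathcal H_{T_i}$ and satisfies $[G_i:G_i^{(\infty)}]\leq8$. As $\Gamma$ is an irreducible cocompact lattice in $G_1\times G_2$, Theorem~\ref{thm:main} applies.
\end{proof}

For the next corollary we need a standard fact.

\begin{lemma}\label{lem:countable}
A group $\Gamma$ as in Theorem~\ref{thm:main} has only countably many finite characters.
\end{lemma}

\begin{proof}
Let $V$ be a finite-dimensional unitary representation of $\Gamma$, and let $\Gamma_0$ be as above. By \cite[Theorem~4.1]{Sha00}, the space $H^1(\Gamma_0,V)$ is a direct sum of spaces $H^1(G_i^{(\infty)},V_i)$, where $V_i\subseteq V$ is a subspace on which the representation extends continuously through $G_i^{(\infty)}$. This group is topologically simple, totally disconnected and non-discrete. It thus acts trivially on $V_i$ and has no non-zero continuous homomorphism to $V_i$. So $H^1(\Gamma_0,V)=0$, and hence $H^1(\Gamma,V)=0$.

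The group $\Gamma$ is finitely generated. By Weil's local rigidity theorem \cite{Wei64}, the vanishing just proved implies that each conjugacy class is open in the compact space $\mathrm{Hom}(\Gamma,\mathrm U(m))$. There are thus finitely many classes for each $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
Let $\Gamma$ act ergodically on $(\Omega,\mu)$. The function $\varphi(\gamma):=\mu(\{\omega\mid\gamma\omega=\omega\})$ is a character, and it is a matrix coefficient of the representation $\int^\oplus_\Omega\ell^2(\Gamma\omega)\,d\mu(\omega)$. By Choquet's theorem, Theorem~\ref{thm:main} and Lemma~\ref{lem:countable}, it is a countable convex combination of $\delta$ and of finite characters.

If the action is not essentially free, then $\varphi\neq\delta$, so some finite character occurs with positive weight. The direct integral then contains a non-zero finite-dimensional subrepresentation. The same is therefore true of $\ell^2(\Gamma\omega)$, for all $\omega$ in a set of positive measure. The diagonal entries of the orthogonal projection onto such a subrepresentation form a non-zero, constant and summable function on $\Gamma\omega$, so this orbit is finite. By ergodicity, $\mu$ is concentrated on one finite orbit.
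\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:simple}]
The infinite simple group $\Gamma$ has dense image in the profinite group $G_i/G_i^{(\infty)}$, which must then be trivial. So all the $G_i$ are topologically simple and Theorem~\ref{thm:main} applies.

(i) Finitely generated linear groups are residually finite, so $\Gamma$ has no non-trivial finite-dimensional representation. The only finite character is thus $1$. The character $\delta$ is extremal because the non-trivial conjugacy classes of $\Gamma$ are infinite.

(ii) Let $\pi$ be such a homomorphism. By (i), we have $\tau\circ\pi=c+(1-c)\delta$ for some $c\in[0,1]$. If $c<1$, the amenable algebra $\pi(\Gamma)''$ has the group von Neumann algebra of $\Gamma$ as a direct summand. This is impossible because $\Gamma$ is not amenable. So $c=1$ and $\pi$ is trivial.

(iii) Let $I$ be a maximal ideal of $C^*(\Gamma)$. The states vanishing on $I$ form a non-empty compact convex invariant set, which contains a character by Theorem~\ref{thm:BBHP}~(i). The characters vanishing on $I$ form a closed face of the set of all characters, so one of them is extremal. By (i), $I$ is contained in the kernel of the trivial or of the regular representation, and is thus equal to it.

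Conversely, the kernel of the trivial representation is maximal. The kernel of the regular representation is contained in some maximal ideal. That ideal is not the kernel of the trivial representation, since $\Gamma$ is not amenable. So the kernel of the regular representation is itself maximal, and the two ideals are distinct.
\end{proof}

\begin{thebibliography}{DGGHL25}

\bibitem[BBHP22]{BBHP22} U.~Bader, R.~Boutonnet, C.~Houdayer and J.~Peterson, \emph{Charmenability of arithmetic groups of product type}, Invent. Math. \textbf{229} (2022), 929--985.

\bibitem[BGL24]{BGL24} U.~Bader, T.~Gelander and A.~Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, preprint (2024).

\bibitem[Bek07]{Bek07} B.~Bekka, \emph{Operator-algebraic superrigidity for $\SL_n(\mathbf Z)$, $n\geq3$}, Invent. Math. \textbf{169} (2007), 401--425.

\bibitem[BG89]{BG89} L.~Boccardo and T.~Gallou\"et, \emph{Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. \textbf{87} (1989), 149--169.

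\bibitem[BH21]{BH21} R.~Boutonnet and C.~Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{133} (2021), 1--46.

\bibitem[BM00a]{BM00a} M.~Burger and S.~Mozes, \emph{Groups acting on trees: from local to global structure}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 113--150.

\bibitem[BM00b]{BM00b} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 151--194.

\bibitem[Con76]{Con76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem[CP24]{CP24} D.~Creutz and J.~Peterson, \emph{Character rigidity for lattices and commensurators}, Amer. J. Math. \textbf{146} (2024).

\bibitem[DGGHL25]{DGGHL25} A.~Dogon, M.~Glasner, Y.~Gorfine, L.~Hanany and A.~Levit, \emph{Non-uniform higher-rank lattices are character rigid}, preprint (2025).

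\bibitem[DV25]{DV25} A.~Dogon and I.~Vigdorovich, \emph{Hyperlinearity, stability and asymptotic spectral gap of higher rank lattices}, preprint (2025).

\bibitem[Mar91]{Mar91} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer-Verlag, Berlin, 1991.

\bibitem[Pet14]{Pet14} J.~Peterson, \emph{Character rigidity for lattices in higher-rank groups}, preprint (2014).

\bibitem[PT16]{PT16} J.~Peterson and A.~Thom, \emph{Character rigidity for special linear groups}, J. Reine Angew. Math. \textbf{716} (2016), 207--228.

\bibitem[Rad17]{Rad17} N.~Radu, \emph{A classification theorem for boundary $2$-transitive automorphism groups of trees}, Invent. Math. \textbf{209} (2017), 1--60.

\bibitem[Rad20]{Rad20} N.~Radu, \emph{New simple lattices in products of trees and their projections}, with an appendix by P.-E.~Caprace, Canad. J. Math. \textbf{72} (2020), 1624--1690.

\bibitem[Sha00]{Sha00} Y.~Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. \textbf{141} (2000), 1--54.

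\bibitem[Ste70]{Ste70} E.~M.~Stein, \emph{Topics in harmonic analysis related to the Littlewood--Paley theory}, Ann. of Math. Stud. \textbf{63}, Princeton University Press, 1970.

\bibitem[SZ94]{SZ94} G.~Stuck and R.~J.~Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups}, Ann. of Math. (2) \textbf{139} (1994), 723--747.

\bibitem[Wei64]{Wei64} A.~Weil, \emph{Remarks on the cohomology of groups}, Ann. of Math. (2) \textbf{80} (1964), 149--157.

\end{thebibliography}

\end{document}
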